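\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\bS}{\mathbb S}
\newcommand{\p}{\partial}
\newcommand{\D}{\nabla}
\newcommand{\e}{\epsilon}
\newcommand{\ex}{\mathfrak e}
\newcommand{\rE}{\mathrm E}
\newcommand{\rL}{\mathrm L}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Sect}[1]{\stepcounter{section}\par\bigskip\noindent\textbf{#1}\par\medskip}
\newcommand{\Sub}[1]{\par\medskip\noindent\textbf{#1}\par\medskip}
\newcommand{\Step}[1]{\par\medskip\noindent\textbf{Step #1.}}

\begin{document}
\begin{center}
\textbf{\large BLOW-UP AND EXPONENTIAL COLLAPSE OF THREE-DIMENSIONAL\\
NEMATIC FLOWS IN A TWISTED CELL}
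\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}
\textbf{ABSTRACT:} We study the simplified Ericksen--Leslie system between two parallel planes in $\R^3$. The director on the upper plane is required to be a fixed rotation of the director on the lower one, and no other symmetry is imposed. We prove that every smooth finite-energy solution of degree $m\neq0$ blows up, in finite time or at $t=\infty$. If its energy per unit height is less than $4\pi(|m|+2)$, then it collapses exponentially onto $|m|$ vertical lines for as long as it stays smooth. Exponential collapse was previously known for equivariant solutions with $|m|\geq3$ near a harmonic map. The main tool is a \L ojasiewicz inequality with optimal exponent, which remains valid when energy concentrates along lines.
\end{quote}

\Sect{I. INTRODUCTION}
\Sub{I.1. BACKGROUND AND MOTIVATION}

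Lin's simplified Ericksen--Leslie system \cite{L1} couples a velocity $u$ and a pressure $\mathrm P$ to a director $\phi$ with values in $\bS^2$:
\begin{equation}\label{EL}
\left\{\begin{aligned}
&\p_t\phi+u\cdot\D\phi=\tau:=\Delta\phi+|\D\phi|^2\phi;\\
&\p_tu+u\cdot\D u-\Delta u=-\D\mathrm P-\D\cdot S,\qquad S:=\D\phi\odot\D\phi;\\
&\D\cdot u=0.
\end{aligned}\right.
\end{equation}
We write $(x,z)\in\R^2\times\R$ for a point of $\R^3$, $\D^h$ for the gradient in $x$, and $e^{\alpha\mathrm R}$ for the rotation by $\alpha$ about $\mathbf e_3$.

Chen, Kim and Yu \cite{CKY} found that twisting the director can produce a singularity. They constructed global solutions with $u=u(x,t)$ and $\phi=e^{\mu z\mathrm R}\psi(x,t)$, where $\psi$ is $m$-equivariant, $|m|\geq3$, and $\psi$ is close to a concentrated harmonic map. The core of such a solution shrinks to the $z$-axis like $e^{-\mu^2t/m^2}$. Their two continuous symmetries reduce \eqref{EL} to one space variable.

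One would like to know whether this collapse is a feature of the three-dimensional flow or only of the ansatz. In general the core can bend, split into strands, braid, and carry smaller cores inside it, so there is no single profile to perturb. The system is also energy supercritical, and no analogue of Struwe's monotonicity formula is known for it.

Here we keep only the boundary condition. Given a height $h>0$ and a twist rate $\mu$ with $0<\mu h\leq\pi$, we require
\begin{equation}\label{BC}
\phi(x,z+h)=e^{\mu h\mathrm R}\phi(x,z),\qquad (u,\mathrm P)(x,z+h)=(u,\mathrm P)(x,z).
\end{equation}
After reflecting $z$ if necessary, this covers every nontrivial rotation about $\mathbf e_3$. The solutions of \cite{CKY} satisfy \eqref{BC} for all $h$ at once.

\Sub{I.2. MAIN RESULTS}

Let $\Omega=\R^2\times(0,h)$. A smooth map $\phi:\R^3\to\bS^2$ is \emph{admissible} if it satisfies \eqref{BC} and $\phi-\mathbf e_3\in\mathrm H^k(\Omega)$ for all $k$. Its \emph{degree} $m$ is the degree of $\phi(\cdot,z)$, which does not depend on $z$. Its energy per unit height and its \emph{core radius} are
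\[
\rE(\phi)=\frac1{2h}\int_\Omega|\D\phi|^2,\qquad
\sigma=\sup_z\|\phi(\cdot,z)-\mathbf e_3\|_{\rL^2(\R^2)}.
\]
A smooth solution of \eqref{EL}--\eqref{BC} on $[0,T)$ is \emph{regular} if $u$, $\D\mathrm P$ and $\phi-\mathbf e_3$ belong to $\mathrm C([0,T);\mathrm H^k(\Omega))$ for all $k$. Its degree is constant. Its total energy $\mathcal E=\rE(\phi)+\frac1{2h}\int_\Omega|u|^2$ obeys
\begin{equation}\label{law}
\mathcal E'(t)=-\frac1h\int_\Omega\big(|\D u|^2+|\tau|^2\big).
\end{equation}
We denote by $\bar u$ the average of $u$ in $z$.

\begin{thm}\label{main}
Let $(u,\phi)$ be a regular solution on $[0,T)$, $T\leq\infty$, with degree $m\neq0$ and $\mathcal E(0)\leq E_0$. The following hold with constants $C$ depending only on $m$ and $E_0$.

\smallskip\noindent
(i). For any value of $E_0$,
\[
\int_0^T\sigma(t)^4\,\mathrm dt\leq C\mu^{-6},\qquad\text{and}\qquad
\sup_x|\D\phi(x,z,t)|\geq\frac1{\sigma(t)}\quad\text{for all }z,t.
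\]
If $T=\infty$, then $\sigma(t)\to0$. Thus $\D\phi$ blows up on every horizontal plane as $t\to\infty$.

\smallskip\noindent
(ii). Suppose that $E_0<4\pi(|m|+2)$. There is $\kappa>0$, depending only on $m$, such that for all $t\in[0,T)$,
\[
\mu^2\sigma(t)^2+\big(\rE(\phi(t))-4\pi|m|\big)+\frac1h\int_\Omega|u-\bar u|^2\ \leq\ Ce^{-2\kappa\mu^2t}.
\]
In particular $\sup_x|\D\phi(x,z,t)|\geq C^{-1}\mu\,e^{\kappa\mu^2t}$ for every $z$.

\smallskip\noindent
(iii). Under the assumption of (ii), there are points $a_1(t),\dots,a_{|m|}(t)\in\R^2$, not necessarily distinct, such that for every $\chi\in\mathrm C^1(\overline\Omega)$ with $\chi$ and $\D^h\chi$ bounded,
\[
\bigg|\frac1{2h}\int_\Omega\chi|\D\phi|^2-\frac{4\pi}h\sum_{k=1}^{|m|}\int_0^h\chi(a_k(t),z)\,\mathrm dz\bigg|
\leq Ce^{-\kappa\mu^2t}\big(\|\chi\|_\infty+\mu^{-1}\|\D^h\chi\|_\infty\big).
\]
\end{thm}

The exponential rate comes from a static inequality.

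\begin{thm}\label{loj}
Let $m\neq0$ and $E_0<4\pi(|m|+2)$. Every admissible map of degree $m$ with $\rE(\phi)\leq E_0$ satisfies
\[
0<\rE(\phi)-4\pi|m|\leq\frac{C(m,E_0)}{\mu^2h}\int_\Omega\big|\Delta\phi+|\D\phi|^2\phi\big|^2.
\]
\end{thm}

\Sub{I.3. SOME REMARKS ON THEOREMS 1.1 AND 1.2}

\noindent\textit{I. Sharpness and scope.}
The solutions of \cite{CKY} with zero circulation show that the exponential law cannot be improved, and that $\kappa\leq m^{-2}$ when $|m|\geq3$.

Both the exponent and the threshold in Theorem \ref{loj} are optimal. Let $\psi_\lambda$ have stereographic coordinate $\lambda\chi(|x|)/(x_1\pm ix_2)$, where $\chi$ is a cut-off and $0$ corresponds to $\mathbf e_3$. Then $e^{\mu z\mathrm R}\psi_\lambda$ has energy tending to $4\pi$ as $\lambda\to0$. It also satisfies $\int|\tau|^2\leq C\lambda^2|\log\lambda|\leq C'\int|\p_z\phi|^2$. Taking $|m|$ disjoint copies of one orientation shows that the exponent is optimal. Adding one copy of each orientation gives maps of degree $m$ with $\tau\to0$ in $\rL^2$ and energy tending to $4\pi(|m|+2)$.

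Three questions are not settled here. We do not decide which solutions are global. Our $\kappa$ comes from a compactness argument and is not explicit. Above the threshold we obtain only the algebraic estimate in (i).

\medskip\noindent\textit{II. The harmonic map heat flow.}
Without the fluid, the lines also converge.

\begin{cor}\label{cor}
Theorem \ref{main} holds, with $u$ omitted, for regular solutions of $\p_t\phi=\Delta\phi+|\D\phi|^2\phi$. If $T=\infty$, the points $a_k$ in (iii) can be taken independent of $t$.
\end{cor}

\noindent\textit{III. Comparison with earlier work.}
Finite time singularities of \eqref{EL} were constructed in \cite{HLLW} in a three-dimensional ball and in \cite{LLWWZ} in the plane. For the axially symmetric heat flow, blow-up along a circle was obtained in \cite{DPPW}. These works and \cite{CKY} treat specially prepared data, while Theorem \ref{main} applies to all data of nonzero degree.

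The use of \L ojasiewicz inequalities for geometric flows goes back to Simon \cite{S}. For maps from surfaces, versions that allow bubbling are due to Topping \cite{T1,T2}, Rupflin \cite{R1,R2} and Waldron \cite{W}. The closest to Theorem \ref{loj} is Topping's inequality for almost holomorphic maps of $\bS^2$. We know of no earlier inequality of this kind that allows concentration along lines. The two-dimensional results do not apply directly to horizontal slices, since the tension of a slice contains the uncontrolled term $\p_z^2\phi$.

Several of our tools are borrowed. The field $Q$ below is the Bogomolny field, whose equivariant form is used in \cite{CKY}. Its curl equation is the conservation law for sphere-valued maps (see \cite{H}). The choice of a good slice and the use of \eqref{vert} follow Lin \cite{L2} and Lin--Rivi\`ere \cite{LR}. The auxiliary velocity in Sect.~IV is modelled on the nudging scheme of \cite{AOT}. The main new steps are the stress estimate of Lemma \ref{stress} and the neck estimate in Sect.~III.3. Both are accurate to the order of the excess energy, however thin the core is.

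\Sub{I.4. ORGANIZATION OF THE ARTICLE}

Sect.~II contains the identities satisfied by $Q$ and $S$, together with three preliminary lemmas. Sect.~III gives the static estimates and proves Theorem \ref{loj}. Theorem \ref{main} and Corollary \ref{cor} are proved in Sect.~IV.

\Sect{II. EQUATIONS OF VARIABLES}

We may replace $h$ by an integer multiple with $\mu h\in[\pi/2,\pi]$, and then rescale parabolically. Neither operation changes the energy per unit height. Reflecting $x_1$ changes the sign of $m$. So from now on
\[
h=1,\qquad \pi/2\leq\mu\leq\pi,\qquad m\geq1 .
\]
In Sects.~II and III, $\phi$ is an admissible map of degree $m$ with $\rE(\phi)\leq E_0$. The constant in $\lesssim$ depends only on $E_0$. Unless another domain is indicated, $\int$ is taken over $\Omega$ and $\|\cdot\|$ is the norm of $\rL^2(\Omega)$. The indices $i,j$ are summed over $1,2$. The operators $\Div$, $\curl$ and $\p^\perp=(-\p_2,\p_1)$ act in $x$. Discs in $\R^2$ are denoted by $D_r$ and balls in $\R^3$ by $B_r$.

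Set $v=\phi-\mathbf e_3$, $\phi_z=\p_z\phi$, $J=\phi\cdot(\p_1\phi\times\p_2\phi)$ and
\[
Q_1=\p_1\phi+\phi\times\p_2\phi,\qquad Q_2=\p_2\phi-\phi\times\p_1\phi=-\phi\times Q_1.
\]
The vectors $Q_1,Q_2$ are orthogonal and have the same length, which we call $q$. We have $q^2=|\D^h\phi|^2-2J$ and $\int_{\R^2}J\,\mathrm dx=4\pi m$. The excess density and the total excess are
\begin{equation}\label{excess}
\ex=q^2+|\phi_z|^2=|\D\phi|^2-2J,\qquad \ell^2=\int\ex=2\rE(\phi)-8\pi m.
\end{equation}
Differentiating $Q$ gives
\begin{equation}\label{dc}
\Div Q=\tau-\p_z\phi_z-\ex\,\phi,\qquad \curl Q=\p_z(\phi\times\phi_z)-\phi\times\tau.
\end{equation}
The inner product of two fields that transform like $\phi$ in \eqref{BC} is periodic. Hence integration by parts in $z$ leaves no boundary terms. Also $\xi\cdot\mathbf e_3=-\xi\cdot v$ whenever $\xi\perp\phi$. For smooth $\eta(x)$ that is bounded together with its derivatives, the third components of \eqref{dc} therefore give
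\begin{equation}\label{third}
\int\p_j\eta\;v\cdot Q_j=-\int\eta\,(\phi_3\ex+\tau\cdot v),\qquad
\int\p_j^\perp\eta\;v\cdot Q_j=\int\eta\;v\cdot(\phi\times\tau).
\end{equation}

The stress satisfies $\D\cdot(S-\frac12|\D\phi|^2\mathrm I)=\tau\cdot\D\phi$. Let $X(x)$ be a smooth horizontal vector field, bounded together with its derivatives. Let $\Sigma^X$ be the traceless symmetric part of the $2\times2$ matrix $\D^hX$. Testing with $X$ gives
\begin{equation}\label{hor}
\frac12\int|\phi_z|^2\Div X=\int\Sigma^X_{ij}S_{ij}+\int\tau\cdot X_j\p_j\phi .
\end{equation}
The vertical component gives
\begin{equation}\label{vert}
\frac{\mathrm d}{\mathrm dz}\int_{\R^2}\eta\,\big(|\D^h\phi|^2-|\phi_z|^2\big)
=-2\int_{\R^2}\big(\eta\,\tau+\p_j\eta\,\p_j\phi\big)\cdot\phi_z.
\end{equation}
Finally $\p_i\phi\cdot Q_j=S_{ij}-J\delta_{ij}$, so that
\begin{equation}\label{bil}
\Sigma^X_{ij}S_{ij}=\Sigma^X_{ij}\,\p_iv\cdot Q_j.
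\end{equation}

The twist enters only through the next lemma.

\begin{lemma}\label{poin}
We have $\sigma\lesssim\|\phi_z\|\leq\ell$, and $\sup_x|\D\phi(x,z)|\geq1/\sigma$ for each $z$. In particular $\ell>0$.
\end{lemma}
\begin{proof}[\bf Proof]
Let $\psi=\phi_1+i\phi_2$. By \eqref{BC}, $|e^{i\mu}-1|\,|\psi(x,z)|\leq\int_z^{z+1}|\phi_z|\,\mathrm dz'$. Hence $\|\psi(\cdot,z)\|_{\rL^2}\leq\|\phi_z\|$ for all $z$. Choose a slice $z=z_1$ on which $\int_{\R^2}|\D\phi|^2\leq2E_0$. Since $|\D\phi_3|\leq|\psi||\D\phi|$, Sobolev's inequality on this slice gives
\[
\|1-\phi_3\|_{\rL^2(\R^2)}\leq\|\D^h\phi_3\|_{\rL^1(\R^2)}\lesssim\|\phi_z\|.
\]
The first claim follows because $\|v(\cdot,z)-v(\cdot,z_1)\|_{\rL^2}\leq\|\phi_z\|$ for $|z-z_1|\leq1$.

As $m\neq0$, every slice contains a point where $|v|=2$. Then $|v|\geq1$ on the disc of radius $1/\sup_x|\D\phi(x,z)|$ around it. This proves the second claim.
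\end{proof}

We need a standard small energy estimate, and include its proof. For a small absolute constant $\e_1$, define
\[
\varrho(y)=\max\big\{s\leq1:\ \|\D\phi\|_{\rL^3(B_s(y))}\leq\e_1\big\},\qquad y\in\R^3 .
\]
This function is positive, $1$-Lipschitz and periodic in $z$. We write $[\,\cdot\,]_{1/2}$ for the H\"older seminorm of exponent $1/2$.

\begin{lemma}\label{small}
There are absolute constants $\e_0,C>0$ with the following properties.

\noindent(a). $\displaystyle\int\varrho^2\big(|\D\phi_z|^2+|\p_zQ|^2\big)\leq C\big(\|\phi_z\|^2+\|\tau\|^2\big)$.

\noindent(b). Suppose that $r\leq1$ and
\begin{equation}\label{eps}
r^{-1}\int_{B_r(y)}|\D\phi|^2+r\int_{B_r(y)}|\tau|^2\leq\e_0.
\end{equation}
Then $\varrho(y)\geq r/8$, and $r^{1/2}[\phi]_{1/2}\leq C$ on $B_{r/16}(y)$.
\end{lemma}
\begin{proof}[\bf Proof]
Let $\p$ be any coordinate derivative, and let $\eta$ be a cut-off in $B_s(y)$ with $s\leq\varrho(y)$. Differentiate the definition of $\tau$ and test with $\eta^2\p\phi$. Since $\phi\cdot\p\phi=0$,
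\[
\int_{B_s}|\D(\eta\p\phi)|^2=\int_{B_s}\Big(|\D\eta|^2|\p\phi|^2+\tau\cdot\p(\eta^2\p\phi)+\eta^2|\D\phi|^2|\p\phi|^2\Big).
\]
The integral of the last term is at most $\e_1^2\|\eta\p\phi\|_{\rL^6}^2$. For small $\e_1$, Sobolev's inequality gives
\begin{equation}\label{cacc}
\int_{B_{s/2}(y)}\big(|\D\p\phi|^2+|\D\phi|^2|\p\phi|^2\big)\leq C\int_{B_s(y)}\big(s^{-2}|\p\phi|^2+|\tau|^2\big).
\end{equation}
Take $\p=\p_z$ and $s=\varrho(y)/2$, divide by $\varrho(y)$, and integrate over $y\in\Omega$. On each ball, $\varrho$ is comparable to its value at the centre. Since $|\p_zQ|\leq C(|\D\phi_z|+|\D\phi||\phi_z|)$, Fubini's theorem proves (a).

For (b), put $\Theta(s)=s^{-1}\int_{B_s(y')}|\D\phi|^2$. Testing the stress identity with the radial field gives $(\sqrt\Theta)'\geq-s^{-1/2}\|\tau\|_{\rL^2(B_s(y'))}$. Hence $\Theta(s)\leq C\e_0$ for $y'\in B_{3r/4}(y)$ and $s\leq r/4$.

Let $y_0$ minimize $\varrho(y')/(3r/4-|y'-y|)$ over $B_{3r/4}(y)$, and suppose that the minimum is less than $1/4$. Put $s=\varrho(y_0)$. Then $\|\D\phi\|_{\rL^3(B_s(y_0))}=\e_1$, and $\varrho\geq s/2$ on $B_s(y_0)$. Cover this ball by a bounded number of balls of radius $s/4$ centred in it. By \eqref{cacc} and Sobolev's inequality, $\e_1^2\leq C\e_0$, which is false for small $\e_0$. So $\varrho(y)\geq3r/16$. The H\"older bound follows from \eqref{cacc} with $s=r/8$ and the embedding $\mathrm H^2\subset\mathrm C^{1/2}$.
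\end{proof}

\begin{lemma}\label{discs}
Let $A\subset\R^2$ have at most $N$ points, and let $r>0$, $L\geq2$. There are $A'\subset A$ and $r'\in[r,(3L)^Nr]$ such that the discs $D_{Lr'}(a)$, $a\in A'$, are disjoint and $\bigcup_{A}D_r(a)\subset\bigcup_{A'}D_{r'}(a)$.
\end{lemma}
\begin{proof}[\bf Proof]
Start with $A'=A$ and $r'=r$. Whenever two discs $D_{Lr'}$ meet, discard one of their centres and multiply $r'$ by $3L$.
\end{proof}

\Sect{III. ESTIMATES OF THE ENERGY BY THE TENSION FIELD}
\Sub{III.1. LOCATION AND SIZE OF THE CORE}

We first confine the core to a bounded number of vertical columns.

\begin{lemma}\label{col}
There are $N,K\geq1$ and $r_0\in(0,1/4]$, depending only on $E_0$, such that the following hold when $\|\tau\|\leq1$.

\noindent(a). There is a set $A$ of at most $N$ points such that $\phi_3(x,z)\geq1/2$ if $\dist(x,A)\geq1$.

\noindent(b). Suppose that $\ell\leq\ell_0:=r_0/K$, and put $r=K\ell$. There is a set $A$ of at most $N$ points such that, if $\dist(x,A)\geq4r$, then $\phi_3(x,z)\geq1/2$ and $r^{1/2}[\phi]_{1/2}\leq C$ on $B_{r/16}(x,z)$.
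\end{lemma}
\begin{proof}[\bf Proof]
Let $r_0=\min\{\e_0,1\}/4$. If \eqref{eps} holds at $y$ and $\phi_3(y)<1/2$, then Lemma \ref{small} gives
\begin{equation}\label{blob}
|v|\geq1/2\quad\text{on }B_{cr}(y),
\end{equation}
with an absolute constant $c>0$.

For (a), take a maximal disjoint family of discs $D=D_{r_0}(a)$ with $\int_{D\times(0,1)}(|\D\phi|^2+|v|^2)>\e$. By Lemma \ref{poin}, their number is $\lesssim1/\e$. Let $A$ consist of their centres. If $\e$ is a small absolute constant and $\dist(x,A)\geq1$, then \eqref{eps} holds at $(x,z)$ with $r=r_0$, and \eqref{blob} is impossible.

For (b), take instead a maximal disjoint family of discs $D=D_{2r}(a)$ with $\int_{D\times(0,1)}|\D\phi|^2>\e_0/8$. Suppose that $\dist(x,A)\geq4r$. Let $\eta$ be a cut-off in $D_{2r}(x)$ equal to $1$ on $D_r(x)$, and set
\begin{equation}\label{H}
H(z)=\int_{\R^2}\eta\,\big(|\D^h\phi|^2-|\phi_z|^2\big).
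\end{equation}
The mean of $H$ is at most $\e_0/8$. By \eqref{vert}, its oscillation is $\lesssim\ell+\ell/r\lesssim1/K$. So for every $z$,
\[
r^{-1}\int_{B_r(x,z)}|\D\phi|^2\leq2\sup H+2r^{-1}\ell^2\leq\e_0/4+C/K.
\]
For large $K$ this gives \eqref{eps}. If \eqref{blob} held, we would have $K\ell\lesssim\sigma\lesssim\ell$, which is false for large $K$.
\end{proof}

The next estimate holds at every energy.

\begin{lemma}\label{all}
We have $\sigma^2\lesssim\|\phi_z\|^2\lesssim\|\tau\|$. If $\|\tau\|\leq1$ and $A$ is the set in Lemma \ref{col}(a), then for some $R_0=R_0(E_0)\geq1$,
\[
\int_{\{\dist(x,A)\geq R_0\}}|\D\phi|^2\lesssim\|\tau\|.
\]
\end{lemma}
\begin{proof}[\bf Proof]
We may assume that $\|\tau\|\leq1$. Apply Lemma \ref{discs} to $A$, with $L=4$ and a large $r$. Choose $\eta(x)$ equal to $0$ on the discs $D_{r'}(a)$, $a\in A'$, and to $1$ outside the discs $D_{2r'}(a)$, with $|\D\eta|\leq C/r$. Test
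\[
\Delta\phi_3+|\D\phi|^2\phi_3=-\tau\cdot v
\]
with $\eta^2$. We have $\phi_3\geq1/2$ where $\eta\neq0$, and $|\D\phi_3|\leq|v||\D\phi|$. Thus
\begin{equation}\label{far}
\int\eta^2|\D\phi|^2\lesssim\|\tau\|\|v\|+r^{-2}\|v\|^2\lesssim\|\tau\|+r^{-2}\|\phi_z\|^2.
\end{equation}
In \eqref{hor}, take $X$ equal to $x-a$ on each $D_{2r'}(a)$ and supported in the discs $D_{4r'}(a)$, with $|\D X|\leq C$. This gives
\[
\|\phi_z\|^2\lesssim r'\|\tau\|+\int\eta^2|\D\phi|^2 .
\]
The constants in these two estimates do not depend on $r$. Fixing $r$ large proves $\|\phi_z\|^2\lesssim\|\tau\|$. The last claim then follows from \eqref{far}.
\end{proof}

\Sub{III.2. ESTIMATES OF THE STRESS}

In this subsection $\ell\leq\ell_0$. When $\|\tau\|\leq1$, we let $A$ be the set in Lemma \ref{col}(b) and put $\mathcal T=\{x:\dist(x,A)<4K\ell\}$. For a function on $\R^2$, write $|f|_\ell=\|f\|_\infty+\ell^{1/2}[f]_{1/2}$. Formula \eqref{bil} alone bounds $\int\Sigma^X_{ij}S_{ij}$ by a multiple of $\ell$. We need a quadratic bound.

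\begin{lemma}\label{stress}
Suppose that $\|\tau\|\leq1$ and that $\Sigma=\Sigma^X$ vanishes on $\mathcal T$. Then
\[
\bigg|\int\Sigma_{ij}S_{ij}-\frac12\int\phi_3\,\ex\,\Div X\bigg|\lesssim|\Sigma|_\ell\,\ell^2+\|\D X\|_\infty\,\ell\,\|\tau\|.
\]
\end{lemma}
\begin{proof}[\bf Proof]
We have $2\p_i\Sigma_{ij}=\p_j\Div X+\p_j^\perp\curl X$. Integrate \eqref{bil} by parts and use \eqref{third}. Since $\|v\|\lesssim\ell$,
\[
\int\Sigma_{ij}S_{ij}=\frac12\int\phi_3\,\ex\,\Div X-\mathcal R+O\big(\|\D X\|_\infty\ell\|\tau\|\big),
\qquad \mathcal R:=\int\Sigma_{ij}\,v\cdot\p_iQ_j .
\]
With $\Delta_2$ the Laplacian in $x$, define on each slice
\[
F=\Delta_2^{-1}\p_i\p_j(\Sigma_{ij}v),\qquad G=\Delta_2^{-1}\p_i\p_j^\perp(\Sigma_{ij}v).
\]
These fields transform like $\phi$ in \eqref{BC}. The Hodge decomposition of $Q$, followed by \eqref{dc}, gives
\[
\mathcal R=\int\big(F\cdot\Div Q+G\cdot\curl Q\big)
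=\int\big(\p_zF\cdot\phi_z-\p_zG\cdot(\phi\times\phi_z)+F\cdot\tau-G\cdot(\phi\times\tau)-\ex\,F\cdot\phi\big).
\]
The Riesz transforms are bounded on $\rL^2$, and $\Sigma$ does not depend on $z$. So the first four terms contribute $\lesssim\|\Sigma\|_\infty(\ell^2+\ell\|\tau\|)$.

For the last term, split the kernels of the second order Riesz transforms at radius $\ell$. They have mean zero on circles. Hence on each slice
\[
\|F\|_\infty\lesssim|\Sigma v|_\ell+\ell^{-1}\|\Sigma v\|_{\rL^2(\R^2)}.
\]
Since $\Sigma$ vanishes on $\mathcal T$, Lemma \ref{col}(b) gives $|\Sigma v|_\ell\lesssim|\Sigma|_\ell$. The other term is at most $\|\Sigma\|_\infty\sigma/\ell\lesssim\|\Sigma\|_\infty$. Therefore $\int\ex|F|\lesssim|\Sigma|_\ell\,\ell^2$.
\end{proof}

We apply this first to a dilation with a logarithmic cut-off.

\begin{lemma}\label{vir}
Suppose that $\|\tau\|\leq1$. For every $\e>0$ there is $C_\e=C(\e,E_0)$ such that
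\[
\|\phi_z\|^2+\int_{\{\dist(x,A)\geq C_\e\ell\}}q^2\leq\e\,\ell^2+C_\e\,\ell\,\|\tau\|.
\]
\end{lemma}
\begin{proof}[\bf Proof]
Apply Lemma \ref{discs} with $r=4K\ell$ and a large $L$. Let $\chi$ be smooth and nonincreasing, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Set
\[
X=\sum_{a\in A'}(x-a)\,\chi\Big(\frac{\log(|x-a|/r')}{\log L}\Big),\qquad g=\tfrac12\Div X.
\]
On $\mathcal T$ we have $g=1$ and $\Sigma^X=0$. For large $L$,
\[
-\tfrac12\leq g\leq1,\qquad|\D X|\lesssim1,\qquad|X|\leq C_L\ell,\qquad|\Sigma^X|_\ell\lesssim1/\log L.
\]
By \eqref{third} with $\eta=1$, $|\int\phi_3\ex|\lesssim\ell\|\tau\|$. Combining this with \eqref{hor} and Lemma \ref{stress}, we obtain
\[
\int\big(g|\phi_z|^2+(1-g)\phi_3\ex\big)\leq\frac{C\ell^2}{\log L}+C_L\,\ell\,\|\tau\|,
\]
with $C$ independent of $L$. Wherever $g\neq1$ we have $\phi_3\geq1/2$. So the integrand is at least $\frac14|\phi_z|^2+\frac12(1-g)q^2$. Since $g=0$ for $\dist(x,A)\geq Lr'$, it remains to take $L$ large.
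\end{proof}

The second application bounds the work done by an ambient flow.

\begin{lemma}\label{work}
Let $U:\R^2\to\R^3$ be smooth and bounded together with its derivatives, with $\p_jU_j=0$. Then
\[
\bigg|\int S:\D U\bigg|\lesssim\|U\|_{\mathrm C^{1,1/2}}\big(\ell^2+\|\tau\|^2\big).
\]
\end{lemma}
\begin{proof}[\bf Proof]
Normalize $\|U\|_{\mathrm C^{1,1/2}}=1$. The claim is trivial if $\|\tau\|>1$, so assume $\|\tau\|\leq1$. Integrating \eqref{vert} in $z$ with $\eta=U_3$ gives $|\int\p_jU_3\,S_{j3}|\leq\ell\|\tau\|$.

For the horizontal part $U^h$, apply Lemma \ref{discs} with $r=4K\ell$ and $L=2$. Let $\chi_a$ be a standard cut-off in $D_{2r'}(a)$ equal to $1$ on $D_{r'}(a)$. Put $Z=\sum_{A'}\chi_a(U^h-U^h(a))$. Then $|Z|\lesssim\ell$ and $|\D Z|_\ell\lesssim1$. By \eqref{hor},
\[
\bigg|\int\Sigma^Z_{ij}S_{ij}\bigg|\lesssim\ell^2+\ell\|\tau\|.
\]
The field $X=U^h-Z$ is locally constant on $\mathcal T$, so Lemma \ref{stress} gives the same bound for $\Sigma^X$. Finally $S_{ij}\p_iU_j=(\Sigma^X+\Sigma^Z)_{ij}S_{ij}$, because $\p_jU_j=0$.
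\end{proof}

\Sub{III.3. THE \L OJASIEWICZ INEQUALITY}

\begin{proof}[\bf Proof of Theorem \ref{loj}]
We must show that $\ell\leq C\|\tau\|$. Suppose not. Then there is a sequence of admissible maps of degree $m$, with $\mu\in[\pi/2,\pi]$ allowed to vary, such that
\[
\|\tau\|=o(\ell),\qquad \ell^2\leq2E_0-8\pi m<16\pi.
\]
We omit the index and pass to subsequences freely. All constants are independent of the index.

There are sets $A_0$ of bounded cardinality for which
\begin{equation}\label{theta}
\theta^2:=\|\tau\|^2+\|\phi_z\|^2+\int_{\{\dist(x,A_0)\geq R_0\}}q^2=o(\ell^2).
\end{equation}
This follows from Lemma \ref{all} if $\ell$ stays away from $0$, and from Lemma \ref{vir} if $\ell\to0$. So almost all the excess is carried by $q$ near $A_0$. We show on one slice that this is impossible.

\Step1 \emph{Choice of the slice.} Put
\[
\beta=|\tau|+|\phi_z|+\varrho\,\big(|\D\phi_z|+|\p_zQ|\big).
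\]
Let $\beta^*\geq\beta$ be the sum of the centred maximal functions of $\beta$ over balls and over vertical segments, with radii at most $1$. Lemma \ref{small}(a) and the maximal theorem give $\|\beta^*\|\leq C\theta$. By Chebyshev's inequality and the weak type $(1,1)$ estimate in $z$, there is a slice, which we translate to $z=0$, such that
\begin{gather}
\int_{\R^2}\beta^*(x,0)^2\,\mathrm dx+\int_{\{\dist(x,A_0)\geq R_0\}}q(x,0)^2\,\mathrm dx\leq C\theta^2,\label{good1}\\
\frac1s\int_{-s}^s\int_{\R^2}\big(|\phi_z|^2+|\tau|^2\big)\leq C\theta^2\qquad\text{for all }s\leq1.\label{good2}
\end{gather}
By \eqref{vert} with $\eta=1$, we have $\int_{\R^2}(q^2-|\phi_z|^2)=\ell^2+O(\theta^2)$ on every slice. Consequently
\begin{equation}\label{full}
\int_{\R^2}q(x,0)^2\,\mathrm dx=(1+o(1))\,\ell^2,\qquad
\frac1s\int_{-s}^s\int_{\R^2}|\D\phi|^2\leq C\quad\text{for all }s\leq1.
\end{equation}
For the rest of this proof, functions are evaluated at $z=0$ unless stated otherwise, and $\|\cdot\|_2$ is the norm of $\rL^2(\R^2)$.

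\Step2 \emph{The concentration points.} Fix $\e_2\leq\e_0/4$ below the threshold of the two-dimensional small energy estimate (see \cite{SU}). Let $s(x)$ be the largest $s\leq1$ with $\int_{D_s(x)}|\D^h\phi|^2\leq\e_2$. This function is positive, $1$-Lipschitz, and equal to $1$ for large $|x|$.

Choose points successively, each minimizing $s$ among those $x$ for which $D_{s(x)}(x)$ misses the discs already chosen. Stop when the minimum is $1$. Each chosen disc carries energy $\e_2$, so their number is bounded. If $s(x)<1$, the first chosen disc that meets $D_{s(x)}(x)$ has radius at most $s(x)$. Its centre is thus within $2s(x)$ of $x$.

Let $A$ consist of these centres and of $A_0$, and put $\delta(x)=\min\{1,\dist(x,A)\}$. We claim that
\begin{equation}\label{rho}
\int_{D_{\delta(x)/2}(x)}|\D^h\phi|^2\leq\e_2,\qquad\varrho(x,0)\geq\delta(x)/32.
\end{equation}
The first bound has just been shown. For the second, let $r=\delta(x)/4$ and define $H$ by \eqref{H}. By \eqref{vert}, \eqref{good2} and \eqref{full}, $H(z)\leq\e_2+C\theta$ for $|z|\leq r$. So the left side of \eqref{eps} at $(x,0)$ is at most $2\e_2+o(1)$, uniformly in $x$. Lemma \ref{small}(b) now applies.

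\Step3 \emph{No single scale carries excess.} Let $f=Q_1-iQ_2$, with values in $\mathbb C^3$, and set
\[
\gamma=\sup_{x\notin A}\|f\|_{\rL^2(D_{\delta(x)/4}(x))}.
\]
We have $2\bar\p f=\Div Q-i\curl Q$, and $|\phi_z|^2=-\phi\cdot\p_z\phi_z$. Let $\tau^h=\Delta_2\phi+|\D^h\phi|^2\phi$ be the tension of the slice. By \eqref{dc} and \eqref{rho},
\begin{equation}\label{dbar0}
\delta|\tau^h|\leq C\beta,\qquad\delta|\bar\p f|\leq C\beta+\delta|f|^2.
\end{equation}

We first show that $\gamma\to0$. Choose $x_*$ at which the norm defining $\gamma$ is at least $\gamma/2$, and rescale by $x=x_*+\delta(x_*)y$. The rescaled sets $A$ converge locally to a finite set $A_\infty$ disjoint from $D_1(0)$. By \eqref{good1}, \eqref{rho}, \eqref{dbar0} and the small energy estimate, the rescaled slices are bounded in $\mathrm H^2_{\rm loc}(\R^2\setminus A_\infty)$. They converge there in $\mathrm H^1_{\rm loc}$ to a harmonic map of finite energy. This map extends to a harmonic map from $\bS^2$ to $\bS^2$ \cite{SU}, so it is holomorphic or antiholomorphic \cite{EW}. For such a map, $\int q^2$ is a multiple of $16\pi$. By \eqref{full} and the energy bound it is less than $16\pi$, hence zero. Thus $\gamma\to0$.

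Apply Ladyzhenskaya's inequality on the discs $D_{\delta(x)/4}(x)$, and sum over a cover of $\R^2\setminus A$ with bounded overlap. This gives
\[
\big\|\delta|f|^2\big\|_2\leq C\gamma\,\big(\|\delta\D^hf\|_2+\|f\|_2\big).
\]
Since $\|\D^h(\delta f)\|_2=2\|\bar\p(\delta f)\|_2$, we also have $\|\delta\D^hf\|_2\leq2\|\delta\bar\p f\|_2+2\|f\|_2$. Inserting these into \eqref{dbar0} and using $\gamma\to0$, we obtain
\begin{equation}\label{dbar}
\|\delta\,\bar\p f\|_2=o(\ell),\qquad\|\delta\,\D^hf\|_2\leq C\ell.
\end{equation}

Now consider the functions $\ell^{-1}\delta(x_*)f(x_*+\delta(x_*)y)$. They are bounded in $\rL^2(\R^2)$ and in $\mathrm H^1_{\rm loc}(\R^2\setminus A_\infty)$. By \eqref{dbar}, their limit is holomorphic off $A_\infty$. Being square integrable, it is entire and therefore zero. The convergence is strong in $\rL^2(D_{1/4}(0))$, so
\begin{equation}\label{gamma}
\gamma=o(\ell).
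\end{equation}

\Step4 \emph{The necks carry no excess.} Fix $a\in A$ and use polar coordinates $(r,\vartheta)$ about $a$. Call a radius $r\leq1/4$ \emph{free} if no point of $A$ has distance from $a$ in $[r/4,4r]$. If $r$ is free, then $\delta(x)\geq|x-a|/2$ for $r/2\leq|x-a|\leq2r$.

Let $[r_1,r_2]$ consist of free radii, and let $\mathcal N$ be the corresponding annulus. Write $Q_r,Q_\vartheta$ for the polar components of $(Q_1,Q_2)$. Then
\[
|Q_\vartheta|=q,\qquad g:=re^{i\vartheta}f=r\,(Q_r-iQ_\vartheta).
\]
Take a radial cut-off $\chi$, equal to $1$ on $[r_1,r_2]$ and supported in $[r_1/2,2r_2]$, with $|\chi'|\leq C/r$. The support of $\chi'$ is covered by a bounded number of discs $D_{\delta(x)/4}(x)$. By \eqref{dbar} and \eqref{gamma},
\[
\int_{\mathcal N}|\p_\vartheta Q_\vartheta|^2\,\mathrm dx\leq\|\D^h(\chi g)\|_2^2=4\|\bar\p(\chi g)\|_2^2
\leq C\|\delta\,\bar\p f\|_2^2+C\gamma^2=o(\ell^2).
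\]
Poincar\'e's inequality on circles then gives
\begin{equation}\label{neck}
\int_{\mathcal N}q^2\,\mathrm dx\leq o(\ell^2)+\int_{r_1}^{r_2}|\Gamma(r,0)|^2\frac{\mathrm dr}r,
\qquad\Gamma(r,z):=\int_{\p D_r(a)}Q_\vartheta(\cdot,z)\,\mathrm ds.
\end{equation}

To estimate the circulation $\Gamma$, we use the curl equation in \eqref{dc}:
\[
\Gamma(r,z)=\int_{D_r(a)}\big(\p_z(\phi\times\phi_z)-\phi\times\tau\big)\,\mathrm dx.
\]
Let $\overline\Gamma(r)$ be the average of $\Gamma(r,\cdot)$ against a standard mollifier supported in $|z|\leq r/128$. After one integration by parts in $z$,
\[
|\overline\Gamma(r)|\leq\frac C{r^2}\int_{D_r(a)\times(-r,r)}\beta\leq Cr\,\beta^*(x,0)\qquad\text{for every }x\in\p D_r(a).
\]
By \eqref{rho}, $\varrho\geq r/128$ on $\p D_r(a)\times\{|z|\leq r/128\}$. There we have $|\p_zQ|\leq C\beta/r$, and so
\[
|\Gamma(r,0)-\overline\Gamma(r)|\leq C\int_{\p D_r(a)}\beta^*\,\mathrm ds.
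\]
It follows that $|\Gamma(r,0)|^2/r\leq C\int_{\p D_r(a)}(\beta^*)^2\,\mathrm ds$. By \eqref{good1} and \eqref{neck}, $\int_{\mathcal N}q^2=o(\ell^2)$, uniformly in $r_1$ and $r_2$.

\Step5 \emph{Conclusion.} Assign each $x$ to a nearest point $a\in A$. The points with $|x-a|\geq R_0$ contribute $o(\ell^2)$ to $\int_{\R^2}q^2$, by \eqref{good1}. The free radii form a bounded number of intervals. So by Step 4, the points with $|x-a|$ free also contribute $o(\ell^2)$.

The remaining radii lie in a bounded number of intervals of the form $[s,16s]$ or $[1/4,R_0]$. At the corresponding points $\delta(x)\geq|x-a|/R_0$. These points are therefore covered by a bounded number of discs $D_{\delta(x)/4}(x)$, and they contribute at most $C\gamma^2=o(\ell^2)$. This contradicts \eqref{full}.
\end{proof}

\Sect{IV. PROOF OF THE MAIN THEOREM}

\begin{proof}[\bf Proof of Theorem \ref{main}]
We keep the normalization of Sect.~II. Undoing it produces the stated powers of $\mu$, and changes $C$ and $\kappa$ by bounded factors.

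\Step1 \emph{Proof of (i).} Lemma \ref{all} gives $\sigma^4\lesssim\|\tau\|^2$, so $\int_0^T\sigma^4\,\mathrm dt\lesssim1$ by \eqref{law}. The gradient bound is in Lemma \ref{poin}. Since $u$ is divergence free, $\frac{\mathrm d}{\mathrm dt}\|v\|^2=2\int v\cdot\tau$. Hence
\[
\Big|\frac{\mathrm d}{\mathrm dt}\|v\|^3\Big|\leq3\|v\|^2\|\tau\|\lesssim\|\tau\|^2.
\]
If $T=\infty$, it follows that $\|v\|$ has a limit. The limit is $0$, since $\|v\|^4\leq\sigma^4$ is integrable. Then $\sigma^2\leq\|v\|^2+2\|v\|\|\phi_z\|\to0$.

\Step2 \emph{A relative energy.} Assume now that $E_0<4\pi(m+2)$. The low frequencies of $u$ need not decay exponentially, so we subtract them.

Let $\e>0$ be small, depending on $m$ and $E_0$. On the interval $t\leq E_0/\e^2$, statement (ii) follows from \eqref{law} and Lemma \ref{poin}. If $T>E_0/\e^2$, there is $t_0\leq E_0/\e^2$ at which $\|\D u\|^2+\|\tau\|^2\leq\e^2$. By Theorem \ref{loj}, $\ell(t_0)\leq C\e$.

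Let $\mathcal K$ be the orthogonal projection of $\rL^2(\Omega)$ onto the functions of $x$ alone whose Fourier transform is supported in the unit disc. Define $U(x,t)\in\R^3$ on $[t_0,T)$ by
\begin{equation}\label{U}
\p_tU+U\cdot\D U-\Delta U+\D\Pi=\mathcal K(u-U),\qquad\D\cdot U=0,\qquad U(t_0)=\mathcal Ku(t_0).
\end{equation}
This is a two-dimensional Navier--Stokes equation for $U^h$ and a linear equation for $U_3$, with a smooth force and a bounded damping term. It has a smooth solution on $[t_0,T)$ with values in every $\mathrm H^k$.

Put $w=u-U$ and $\mathcal G=\ell^2+\|w\|^2$. Plancherel's theorem gives $\|w-\mathcal Kw\|\leq\|\D w\|$, and likewise for $u$. In particular $\mathcal G(t_0)\leq C\e^2$. Subtract \eqref{U} from the momentum equation and test with $w$. Adding the identity $\frac{\mathrm d}{\mathrm dt}\rE(\phi)=-\|\tau\|^2-\int S:\D u$, we get
\[
\tfrac12\mathcal G'+\|\tau\|^2+\|\D w\|^2+\|\mathcal Kw\|^2=-\int(S+w\otimes w):\D U.
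\]
We use Lemma \ref{work} and Theorem \ref{loj} with the energy bound $4\pi m+1$, so that $\ell_0\leq1$ and their constants depend only on $m$. As long as $\ell\leq\ell_0$, they give
\[
\tfrac12\mathcal G'+\|\tau\|^2+\|w\|^2\leq C_m\|U\|_{\mathrm C^{1,1/2}}\big(\|\tau\|^2+\|w\|^2\big).
\]
Consider an interval $[t_0,t_1]$ on which
\[
(\mathrm A.1)\quad\ell\leq\ell_0,\qquad\qquad(\mathrm A.2)\quad C_m\|U\|_{\mathrm C^{1,1/2}}\leq1/2 .
\]
There $\mathcal G'\leq-\|\tau\|^2-\|w\|^2\leq-2\kappa\mathcal G$, with $\kappa=\kappa(m)>0$. Thus
\begin{equation}\label{decay}
\mathcal G(t)\leq C\e^2e^{-2\kappa(t-t_0)},\qquad\int_{t_0}^{t_1}\|w\|\,\mathrm dt\leq C\e.
\end{equation}

\Step3 \emph{Closing the bootstrap.} By \eqref{decay} and the energy identity for \eqref{U},
\[
\|U\|^2+\int_{t_0}^{t_1}\|\D U\|^2\,\mathrm dt\leq C.
\]
Let $Y=\|\D^3U\|$, so that $Y(t_0)\leq\e$. We differentiate \eqref{U} three times. Ladyzhenskaya's inequality and the interpolation $\|\D^2U\|\|\D^3U\|\leq\|\D U\|\|\D^4U\|$ give
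\begin{align*}
\tfrac12(Y^2)'+\|\D^4U\|^2
&\leq C\int\big(|\D U||\D^3U|^2+|\D^2U|^2|\D^3U|\big)+\|w\|Y\\
&\leq C\|\D U\|\,\|\D^4U\|\,Y+\|w\|Y.
\end{align*}
By the inequalities of Young and Gronwall, $Y\leq C\e$ on $[t_0,t_1]$. Therefore
\[
\|U\|_{\mathrm C^{1,1/2}}\leq C\big(\|U\|^{2/3}Y^{1/3}+\|U\|^{1/6}Y^{5/6}\big)\leq C\e^{1/3},\qquad\ell\leq C\e.
\]
These bounds hold at $t_0$, and their constants do not depend on $t_1$ or $\e$. For small $\e$ they strictly improve (A.1) and (A.2). By continuity, \eqref{decay} holds on $[t_0,T)$. Since $\sigma\lesssim\ell$ and $\|u-\bar u\|\leq\|w\|$, this proves (ii).

\Step4 \emph{Proof of (iii).} Fix $t$. It suffices to prove the estimate with $C\ell$ in place of the exponential, and we may assume that $\ell\leq1$. Choose a slice $z=z_1$ with $\int_{\R^2}q^2\leq\ell^2$, and let $\psi=\phi(\cdot,z_1)$.

For $b\in\bS^2$ with $b_3\leq0$, there is a $1$-form $\omega_b$ on $\bS^2\setminus\{b\}$ with
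\[
\mathrm d\omega_b=\text{area}-4\pi\delta_b,\qquad|\omega_b(\xi)|\leq C\,\frac{|\xi-\mathbf e_3|}{|\xi-b|}.
\]
Indeed, take the primitive that is invariant under rotations about $b$, and subtract the differential of a linear function to make it vanish at $\mathbf e_3$. If $b$ is a regular value of $\psi$, Stokes' theorem gives
\[
\bigg|\int_{\R^2}\eta\,J(\cdot,z_1)-4\pi\sum_{\psi(a)=b}\eta(a)\operatorname{sgn}J(a,z_1)\bigg|
\leq\|\D\eta\|_\infty\int_{\R^2}|\psi^*\omega_b|.
\]
The average of the last integral over $b$ is $\lesssim\int_{\R^2}|v||\D^h\phi|\lesssim\ell$. Since $q^2\geq4J_-$, the values $b$ having a preimage with $J<0$ form a set of area at most $\ell^2/4$. By Sard's theorem and Chebyshev's inequality, we can choose a regular value $b$ outside this set with $\int|\psi^*\omega_b|\lesssim\ell$. It has exactly $m$ preimages $a_1,\dots,a_m$.

The pull-back of the area form by $\phi$ is closed. Hence $|\frac{\mathrm d}{\mathrm dz}\int_{\R^2}\eta J|\leq\int_{\R^2}|\D\eta||\phi_z||\D^h\phi|$. It follows that for every $z\in[0,1]$,
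\[
\bigg|\int_{\R^2}\eta\,J(\cdot,z)-4\pi\sum_k\eta(a_k)\bigg|\lesssim\ell\,\|\D\eta\|_\infty.
\]
Take $\eta=\chi(\cdot,z)$ and integrate in $z$. Since $\frac12|\D\phi|^2=J+\frac12\ex$, this proves (iii).
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{cor}]
The argument above applies with $u=U=0$. Suppose that $T=\infty$. By (ii) and the energy law, $\int_t^\infty\|\tau\|^2\leq Ce^{-2\kappa t}$. Summing over unit intervals gives $\int_t^\infty\|\tau\|\leq Ce^{-\kappa t}$. For $\eta=\eta(x)$,
\[
\frac{\mathrm d}{\mathrm dt}\,\frac12\int\eta|\D\phi|^2=-\int\eta|\tau|^2-\int\p_j\eta\;\tau\cdot\p_j\phi .
\]
Together with (iii), this shows that the measures $\sum_k\delta_{a_k(t)}$ are Cauchy in the bounded Lipschitz distance, at rate $e^{-\kappa t}$. Their limit is again a sum of $m$ Dirac masses, whose locations may replace the $a_k(t)$.
\end{proof}

\end{document}
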